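\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\d{\partial}
\def\h{\mathfrak h}
\def\g{\mathfrak g}
\def\z{\mathfrak z}
\def\E{\mathcal E}
\def\X{\mathbb X}
\def\W{\mathbb W}
\def\la{\lambda}
\def\ep{\epsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Classification of semisimple bi-Hamiltonian structures of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Semisimple bi-Hamiltonian structures are classified by their central
  invariants, but only as formal series in the dispersion parameter. We
  determine which of them are Miura equivalent to a pair of differential
  operators of finite order, in any number of components, assuming only that
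  the central invariants are non-zero. This happens if and only if the
  dispersion relation is rational and its branches have integer Cartan
  numbers. We construct all such structures. They are reductions of products of
  classical $W$-algebras and free fields, and they are parametrized by
  finite-dimensional data on a union of rational curves.
\end{abstract}

\section{Introduction}

The Poisson pencils of the KdV and Camassa--Holm equations,
\[
  2(u-\la)\d_x+u_x+\ep^2\d_x^3,\qquad 2(u-\la)\d_x+u_x-\ep^2\la\,\d_x^3,
\]
are two deformations of one pencil of hydrodynamic type. Dubrovin and Zhang
\cite{DZ} proposed to classify, up to Miura transformations, all $n$-component
Poisson pencils
\begin{equation}\label{pencil}
  \Pi_\la=\Pi_2-\la\Pi_1=P_\la+\sum_{k\ge1}\ep^k\,\Pi^{[k]}_\la .
\end{equation}
Here $P_\la$ is the first-order operator of a flat pencil of metrics $g_\la$,
and $\Pi^{[k]}_\la$ is a homogeneous differential operator of degree $k+1$. In
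the semisimple case the classes correspond to $n$ arbitrary functions
$s_i(u^i)$, the central invariants \cite{LZ,DLZ1,CPS}.

This classification is formal. We say that \eqref{pencil} has \emph{finite
order} if the series terminates, and we ask which classes contain a pencil of
finite order.

Earlier classifications fix the shape of the operators in advance. Starting
from the trios of Olver and Rosenau \cite{OR}, Lorenzoni, Savoldi and Vitolo
\cite{LSV} classified the two-component pencils with a single dispersive term,
of order two or three. For more components see \cite{LV,LOV}. Bolsinov,
Konyaev and Matveev \cite{BKM} classified generic pairs of operators of order
three whose leading parts have Darboux coordinates. The main examples of higher
order are the Drinfeld--Sokolov and constrained KP pencils, whose central
invariants were computed in \cite{DLZ2,LZZ}. We make no assumption on the order
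or shape of the operators, and we do not require the flat pencil to be exact,
homogeneous or irreducible.

At a constant field $u$ the operator $\Pi_\la$ becomes
$\pi_\la(u,\ep\d_x)\d_x$, where $\pi_\la=\pi_2-\la\pi_1$ is its symbol. The
characteristic polynomial
\[
  R(u,p,\la)=\det\big(\la-\pi_2(u,p)\pi_1(u,p)^{-1}\big)
\]
is Miura invariant \cite{DLZ2,LPR}, and we call $R=0$ the \em{dispersion
relation}. As we show in the Appendix, its branches are, to all orders,
\begin{equation}\label{disp}
  \tau_i(u,\la)^2+4s_i(\la)\,p^2=0,\qquad i=1,\dots,n,
\end{equation}
where $\tau_i$ is the flat coordinate of $g_\la$ of norm one that vanishes at
$\la=u^i$. The following criterion is therefore a condition on the flat pencil
and the central invariants alone.

\begin{theorem}\label{th1}
  Let $\Pi_\la$ be a semisimple pencil none of whose central invariants
  vanishes identically. Near a generic point, $\Pi_\la$ is Miura equivalent to
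  a pencil of finite order if and only if
  \begin{itemize}
  \item[\rm(R)] $R(u,p,\la)$ is a rational function of $p$, and
  \item[\rm(I)] for any two solutions $p=a(u,\la)$, $p=b(u,\la)$ of $R=0$, the
    number $2g_\la(da,db)/g_\la(da,da)$ is an integer.
  \end{itemize}
\end{theorem}

Most of the work lies in the sufficiency, which we prove by constructing all
the pencils in question. The input is a \emph{spectral datum}, defined
precisely in Section~\ref{sec:data}. It consists of a compact curve
$C=C_1\sqcup\dots\sqcup C_N$ with two meromorphic functions $F$ and $\sigma$,
an algebraic function $t$ on each $C_\nu$ with values in a Cartan subalgebra of
a simple Lie algebra $\g_\nu$, and $N$ linear conditions on finitely many
Puiseux coefficients of $t$. The roots vanish on $t$ only at $n$ simple branch
points $z_i$, where $\alpha_i(t)=0$.

\begin{theorem}\label{th2}
  Every spectral datum defines a semisimple pencil of finite order. It is the
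  reduction, by $N$ Virasoro constraints, of a product of free fields and
  classical $W$-algebras of the $\g_\nu$. Its canonical coordinates, metrics
  and central invariants are
  \begin{equation}\label{main}
    u^i=F(z_i),\quad
    g_\la^{-1}=-\sum_i\Res_{z_i}\langle d_ut,d_ut\rangle\frac{\sigma\,dF}{F-\la},
    \quad
    s_i=-\frac{\sigma(z_i)}{4\langle\alpha_i,\alpha_i\rangle}.
  \end{equation}
  Every pencil as in Theorem~\ref{th1} that satisfies {\rm(R)} and {\rm(I)} is
  Miura equivalent, near a generic point, to one of these.
\end{theorem}

The curves $C_\nu$ turn out to be rational, and $\deg F\le n$. In particular
the central invariants of a pencil of finite order are algebraic functions of
degree at most $n$. This accounts for the square roots found in
\cite[Appendix]{LSV}.

Several ideas in the proofs come from elsewhere. Flat diagonal metrics were
obtained from residues by Krichever \cite{Kr}. Brackets on spaces of Lax
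operators that depend on a meromorphic one-form go back to \cite{RS,KP}. The
Lie algebra on the kernel of a Poisson structure is a standard tool for
finite-dimensional pencils \cite{BI}. Our reduction imitates the light-cone
gauge of string theory \cite{GGRT}.

Section 2 contains the definitions. In Section 3 we pass from a pencil to a
spectral datum, and in Section 4 from a spectral datum to a pencil of finite
order. In Section 5 we recover known examples and give further families.

\section{Flat pencils, $W$-algebras and spectral data}

\subsection{Flat pencils and their periods}

All objects are holomorphic. The fields take values in a polydisc $M$, which we
shrink around a generic point when convenient. In canonical coordinates
$g^{ij}_\la=f^i(u^i-\la)\delta^{ij}$, and the roots of $R$ are
\begin{equation}\label{roots}
  \la_i(u,p)=u^i+f^is_i(u^i)\,p^2+O(p^4).
\end{equation}
This is the normalization of $s_i$ in \cite{LSV}. Two deformations of $P_\la$
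with equal central invariants are Miura equivalent \cite{DLZ1}.

We write $(\,,)$ for $g_\la$, and call a function $a$ \emph{flat} if
$\nabla da=0$. After the substitution $u^i=\la+y^2$ the covariant metric is
holomorphic, flat and non-degenerate at $y=0$, and $y\mapsto-y$ is an isometry.
Hence there is a flat function $\tau_i$, unique up to sign, that is odd in $y$
and has $(d\tau_i,d\tau_i)=1$. It satisfies $\tau_i^2=4(u^i-\la)/f^i+\dots$,
and the isometry acts on flat functions by
\begin{equation}\label{refl}
  b\mapsto b-2(db,d\tau_i)\,\tau_i .
\end{equation}

\subsection{Higher-order operators: $W$-algebras}\label{sec:W}

We use the following standard facts \cite{DS,Fr}. Let $\g$ be simple, with root
system $\Phi$, Cartan subalgebra $\h$ and invariant form $\langle\,,\rangle$.
Let $L\subset\Phi$ be generated by some of the simple roots. Let $\mathfrak l$
be its Levi subalgebra, $\h_L$ the span of its coroots, $e_L$ the sum of its
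simple root vectors, and $f_L$ the opposite element of the principal
$\mathfrak{sl}_2$-triple.

The space $\Op(L)$ of \emph{opers} $\ep\d_x+e_L+V$, $V\in\mathfrak l^{f_L}$,
carries a polynomial Poisson bracket. The components of $V$ of height $1-d$ are
the \emph{generators of weight $d$}. At $\ep=0$ they are coordinates on
$\h/W(L)$. The space $\Op(\emptyset)$ consists of free fields $J\in\h$ with
Poisson operator $\d_x$. An isometry of $\h$ that preserves $L$ acts linearly
on the generators, through its class modulo $W(L)$, and preserves the bracket.

For $L\subset L'$, bringing $\ep\d_x+e_{L'}+V$ to canonical form defines the
\emph{Miura map} $\Op(L)\to\Op(L')$. These maps are Poisson, polynomial and
compatible with composition. They are homogeneous if $\ep\d_x$ has weight one,
and at $\ep=0$ they are the projections $\h/W(L)\to\h/W(L')$. We write $m$ for
the map $\Op(\emptyset)\to\Op(\Phi)$, and $\mathcal J=dm\,\d_x\,dm^*$ for the
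Poisson operator of $\Op(\Phi)$. At a constant oper $m(t)$, the symbol of
$\mathcal J$ is degenerate at $p=\alpha(t)$ for every root $\alpha$.

The generator of weight two is
$T=\frac12\langle J,J\rangle-\ep\langle Q,J_x\rangle$, with $Q\in\h$ constant.
It generates the reparametrizations of $x$, namely
$\delta J=(fJ)_x+\ep Qf_{xx}$. The other generators of $\Op(\Phi)$ are
\emph{primary}: they transform as $d$-differentials.

\subsection{Spectral data}\label{sec:data}

Let $C=C_1\sqcup\dots\sqcup C_N$ be a union of compact Riemann surfaces. On
each $C_\nu$ fix meromorphic functions $F\ne\text{const}$ and $\sigma\ne0$, and
put
\[
  \omega_\la=\frac{\sigma\,dF}{F-\la}.
\]
Fix also an irreducible reduced root system $\Phi=\Phi_\nu$ and, outside
finitely many points, a local system with fibre $\h$ and monodromy in
$\operatorname{Aut}\Phi$. Let $t$ be a meromorphic section, given by Puiseux
series at the deleted points. We impose four conditions.

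\begin{itemize}
\item[(S1)] There are $n$ points $z_i$ near which $t$ is bounded, the monodromy
  is the reflection in a root $\alpha_i$, and $\alpha_i(t)^2$ has a simple
  zero. The functions $\alpha(t)$ are non-constant and have no other zeros on
  $C$. At the $z_i$, both $\sigma$ and $dF$ are finite and non-zero, and the
  values $u^i=F(z_i)$ are distinct.
\end{itemize}

Let $Z\subset C\setminus\{z_i\}$ be a finite set containing all other
singularities of $t$ and of the local system, the poles of $F$, and the zeros
and poles of $\sigma\,dF$. Let $\E$ be the sheaf of meromorphic sections $\xi$
such that all ratios $\alpha(\xi)/\alpha(t)$ are locally bounded. For generic
$\la$, let $\E^\perp\cong\E^*\otimes K_C$ be the sheaf of those $\xi'$ for
which $\langle\xi,\xi'\rangle\omega_\la$ is holomorphic for all $\xi\in\E$.
Denote their formal stalks by $\Lambda_z$ and $\Lambda^\perp_z$. For $z\in Z$
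these do not depend on $\la$, and $\Lambda_z$ contains all bounded sections.

\begin{itemize}
\item[(S2)] $\Lambda_z^\perp\subset\Lambda_z$ for all $z\in Z$.
\end{itemize}

Put $H_z=\Lambda_z/\Lambda_z^\perp$ and
\[
  H=\bigoplus_{z\in Z}H_z,\qquad E_\la=H\oplus\bigoplus_{F(z)=\la}\h_z .
\]
The sum of the residues of $\langle\xi,\xi'\rangle\omega_\la$ is a
non-degenerate symmetric form $q_\la$ on $E_\la$. Let $[t]=\sum_\nu[t]_\nu$ be
the class of $t$ in $E_\la$, split according to the components of $C$.

\begin{itemize}
\item[(S3)] $\dim E_\la=n+2N$.
\item[(S4)] We are given $\ell_1,\dots,\ell_N\in H^*$ that span an isotropic
  subspace for every $q_\la^{-1}$, and $\det\big(\ell_j([t]_\nu)\big)\neq0$.
\end{itemize}

Such a collection is a \emph{spectral datum}. Its parts $(C_\nu,\Phi_\nu,t)$
are its \emph{blocks}.

\begin{lemma}\label{lem:RR}
  If {\rm(S1)} and {\rm(S2)} hold, then
  $\dim E_\la=n+2N-2\dim H^1(\E)$. So {\rm(S3)} is equivalent to $H^1(\E)=0$,
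  and to $H^0(\E^\perp)=0$.
\end{lemma}

\begin{proof}
  At $z_i$, the sheaf $\E$ consists of the bounded sections, and $\E^\perp/\E$
  is spanned by $\alpha_i^\vee(z-z_i)^{-1/2}$. Hence
  $\dim E_\la-n=\chi(\E)-\chi(\E^\perp)=2\chi(\E)$, by Serre duality.

  For $\xi\in H^0(\E)$ each $c_\alpha=\alpha(\xi)/\alpha(t)$ is constant. If
  $\alpha+\beta$ is a root, then $\alpha(t)/\beta(t)$ is not constant by (S1),
  so $c_\alpha=c_{\alpha+\beta}=c_\beta$. Thus $\xi$ is a multiple of $t$ on
  each $C_\nu$, and $\dim H^0(\E)=N$.
\end{proof}

Now let $t$ vary in a family, with the pole orders of all $\alpha(t)$ fixed.
Define $f^i$ by
\begin{equation}\label{fi}
  \sigma\,\alpha_i(t)^2=4\langle\alpha_i,\alpha_i\rangle\,(u^i-F)/f^i+\dots
  \quad\text{near }z_i .
\end{equation}
The residue theorem gives $q_\la([t]_\nu,[t]_\nu)=0$ and
\begin{equation}\label{iso}
  q_\la(d[t],d[t])=-\sum_i\Res_{z_i}\langle d_ut,d_ut\rangle\omega_\la
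  =\sum_i\frac{(du^i)^2}{f^i(u^i-\la)} .
\end{equation}

\section{From pencils to spectral data}

In this section $\Pi_\la$ is semisimple and no $s_i$ vanishes identically. A
pencil of finite order obviously satisfies (R).

\begin{lemma}\label{lem:roots}
  Assume {\rm(R)}, and let $\Phi_\la$ be the set of solutions $p=a(u,\la)$ of
  $R=0$. For generic $\la$ they are simple, flat and have $(da,da)\ne0$. The
  set $\Phi_\la$ is stable under the reflections in its elements. No branch
  tends to zero, even at $\la=\infty$, except
  $\pm a_i=\pm\tau_i/\sqrt{-4s_i}$ at $\la=u^i$. If {\rm(I)} also holds, then
  $\Phi_\la$ is a reduced root system.
\end{lemma}

\begin{proof}
  The numerator of $R$, in lowest terms, has degree $n$ in $\la$. This degree
  does not drop at $p=0$, where its roots $u^i$ are simple. It has no factor
  independent of $\la$, and none independent of $p$ by \eqref{roots}. So its
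  zero set in $\mathbb P^1\times\mathbb P^1$ is reduced and meets $p=0$ only at
  the smooth points $(0,u^i)$, and every component passes through one of them.

  By \eqref{disp}, each solution is therefore an analytic continuation of some
  $a_i$. It is flat, and $(da,da)$ is a continuation of $-1/(4s_i)$.
  Continuation around $u^i=\la$ permutes the solutions and acts by
  \eqref{refl}. This gives stability under the reflection in $a_i$, and so in
  any of its continuations. The only solutions proportional to $a_i$ are
  $\pm a_i$, since no other vanishes at $u^i$.
\end{proof}

\begin{proposition}\label{pr:nec}
  A pencil of finite order satisfies {\rm(I)}.
\end{proposition}

\begin{proof}
  Set $\ep=1$, fix generic $(u,\la)$ and put $S(p)=p\,\pi_\la(u,p)$. Let
  $\mathfrak k$ be the finite-dimensional space of solutions of
  $S(\d_x)\xi=0$. For $\xi,\eta\in\mathfrak k$ let $[\xi,\eta]$ be the
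  variational derivative of $\xi\cdot\Pi_\la\eta$ at the constant field $u$.
  This is the linearization of a Poisson structure on its kernel, so
  $\mathfrak k$ is a Lie algebra.

  It is graded by the generalized eigenspaces $\mathfrak k_c$ of $\d_x$. Here
  $\mathfrak k_0=T^*_uM$, and for $a\in\Phi_\la$ the space $\mathfrak k_a$ is
  spanned by a single vector $e_a=v_ae^{ax}$. At a simple zero of $\det S$, the
  residue in Lemma~\ref{lem:transport} is the eigenvalue of
  $\operatorname{ad}\xi$ on $e_a$. Hence
  \[
    [\xi,e_a]=(\xi,da)\,e_a,\qquad\xi\in\mathfrak k_0 .
  \]
  Differentiating $S(u,a)v_a=0$ in $u$ gives
  \[
    [e_{-a},e_a]=v_{-a}^T(d_uS)v_a=-(v_{-a}^TS_pv_a)\,da ,
  \]
  and the coefficient is non-zero because the zero is simple. So $e_{\pm a}$
  generate a copy of $\mathfrak{sl}_2$ with Cartan element $2\,da/(da,da)$. Its
  eigenvalue on $e_b$ is an integer.
\end{proof}

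\begin{proposition}\label{pr:data}
  If {\rm(R)} and {\rm(I)} hold, there is a family $t(u,z)$, $u\in M$, of
  spectral data with the same $C,F,\sigma,\ell_j$, such that the $\ell_j([t])$
  are constant and \eqref{main} holds.
\end{proposition}

\begin{proof}
  Near any $\la_1\neq u^i$, including $\infty$, there are flat coordinates
  $x^k(u,\la)$ holomorphic in $\la$. Each $a\in\Phi_\la$ has the form
  $c_0(\la)+\sum c_k(\la)x^k$. So its singularities other than the $u^i$ do not
  move with $u$. The monodromy at $u^i$ is a reflection, and fixes every
  irreducible component of $\Phi_\la$. The components therefore form a covering
  $F:C\to\mathbb P^1$ that does not depend on $u$.

  Let $\h_z$ be dual to the span of the component $z$. Define $t(u,z)\in\h_z$
  by evaluating the roots at $u$. The form $(d\,\cdot,d\,\cdot)$ is Weyl
  invariant and independent of $u$, so
  \begin{equation}\label{gram}
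    (d\alpha(t),d\beta(t))=\langle\alpha,\beta\rangle/\sigma(z)
  \end{equation}
  for a meromorphic function $\sigma$ on $C$. Lemma~\ref{lem:roots} gives (S1).
  We have $\sigma a_i^2=\langle\alpha_i,\alpha_i\rangle\tau_i^2$, which gives
  \eqref{fi} and \eqref{main}. After shrinking $M$, the pole orders are
  constant. We take for $Z$ a union of fibres of $F$.

  \emph{Condition (S2).} Let $z\in Z$, and let $\xi\in\Lambda_z^\perp$ be
  convergent. Put $f_\xi=\sum\sigma\langle\xi,t\rangle$, summed over the points
  of $F^{-1}(\la)$ near $z$. If $F(z)$ is finite, then $f_\xi\,d\la$ is the
  trace of a holomorphic form, so $f_\xi$ is holomorphic at $\la=F(z)$. By
  \eqref{gram}, so is $(df_\xi,df_{\xi'})=\sum\sigma\langle\xi,\xi'\rangle$. If
  $F(z)=\infty$, both functions are $O(1/\la)$ for the same reason. In either
  case $\Res_z\langle\xi,\xi'\rangle\omega=0$ for a generic member $\omega$ of
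  the family $\omega_\la$. Thus
  $\Lambda_z^\perp\subset\Lambda_z^{\perp\perp}=\Lambda_z$.

  \emph{Condition (S3).} By \eqref{iso}, $u\mapsto[t]$ is an isometric
  immersion of $(M,g_\la)$ in $E_\la$. Its normal space is non-degenerate and
  contains the $N$ independent, isotropic and mutually orthogonal vectors
  $[t]_\nu$. So $\dim E_\la\ge n+2N$, and Lemma~\ref{lem:RR} gives equality.

  \emph{Condition (S4).} For $e\in\bigoplus\h_z\subset E_\la$, write
  $e=e^\top+e^\bot$ for its tangent and normal parts. The flat function
  $q_\la(e,[t])$ has gradient $e^\top$. By \eqref{gram}, $e^\top$ has the same
  norm as $e$. So the vectors $e^\bot$ span an isotropic subspace $\mathcal L$
  of the normal space. Its pairing with the $[t]_\nu$ has rank $N$, so
  $\mathcal L$ is maximal isotropic there.

  Flatness of $q_\la(e,[t])$ says that the second fundamental form
  $\mathrm{II}$ is orthogonal to $\mathcal L$. So $\mathrm{II}$ takes values in
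  $\mathcal L$, and $\d_ie^\bot=-\mathrm{II}(\d_i,e^\top)\in\mathcal L$. Thus
  $\mathcal L$ does not depend on $u$. It consists exactly of the normal
  vectors orthogonal to all $e$, that is, of those lying in $H$. Under $q_\la$
  it corresponds to the space of linear forms on $H$ that are constant along
  $M$. This space does not depend on $\la$, and we take a basis $\ell_j$ of it.
\end{proof}

\section{From spectral data to pencils of finite order}

Fix a spectral datum. We construct a space $\X$ of families of opers
parametrized by $C$, and obtain the pencil on its quotient by
reparametrizations. Fields are formal series in $\ep$ whose leading terms are
close to their \emph{base values}, which are those given by $t$.

\subsection{Free fields at a singular point}

Let $z\in Z$, with local coordinate $\zeta$ and monodromy $w$. Write series as
sums of terms $c_q\zeta^{-q}$, and define $q_0\in\mathbb Z$ by
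$\omega_\la=(\text{unit})\,\zeta^{q_0}d\zeta/\zeta$. Let $\kappa_\alpha\ge0$ be
the pole order of $\alpha(t)$.

We define a tree of subsystems, called \emph{nodes}, with top node $\Phi$. For
a node $\Psi$ put
\[
  \kappa=\max_{\alpha\in\Psi}\kappa_\alpha,\qquad
  L=\{\alpha\in\Psi:\kappa_\alpha<\kappa\},\qquad \h_\Psi=\z_\Psi\oplus\h_L ,
\]
the last sum being orthogonal. The nodes directly below $\Psi$ are the unions
of the $w$-orbits of components of $L$. Then $\h=\bigoplus\z_\Psi$. On
$\z_\Psi$, the lattice $\Lambda_z$ consists of the series with exponents
$q\le\kappa$, and $\Lambda_z^\perp$ of those with $q<q_0-\kappa$.

For $\hat t\in\Lambda_z$, let $t_\Psi\in\z_\Psi$ be the coefficient of
$\zeta^{-\kappa}$. Near the base value, $\beta(t_\Psi)\ne0$ for
$\beta\in\Psi\setminus L$. Choose simple roots for which all these subsystems
are standard. We can also require that $w$ preserve the positive roots of the
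nodes with $\kappa=0$, because there it fixes the regular vector $t_\Psi$.

The Miura map does not commute with $w$, so we correct it. Given a set of roots
$\beta$, let $\mathcal R$ be the differential algebra generated by $1/\beta(J)$
and $\beta(\d_x^kJ)/\beta(J)$. Call a substitution
$J\mapsto J+\sum_{k\ge1}\ep^kG_k$ \emph{small} if $G_k\in\h\otimes\mathcal R$
has differential degree $k$ and is homogeneous of degree $1-k$ in $J$. Small
substitutions form a pro-unipotent group, closed under rational powers.

\begin{lemma}\label{lem:equiv}
  For each node there is a formal homogeneous Poisson map
  $\mu_\Psi:\Op(L)\to\Op(\Psi)$ that commutes with $w$. It is the Miura map
  composed with an automorphism of $\Op(L)$ that involves only the fields on
  $\h_\Psi$, is regular off the hyperplanes $\beta\in\Psi\setminus L$, and
  lifts to a substitution that is small for these roots. For $\kappa=0$ it is
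  the Miura map.
\end{lemma}

\begin{proof}
  We work on $\h_\Psi$. For a simple root $\alpha$, the Miura map is invariant
  under $J\mapsto J-\phi\,\alpha^\vee$, where
  $\phi=\alpha(J)\pm\ep\,\d_x\log\phi$, with the sign fixed by that of $Q$.
  This is a reflection composed with a substitution that is small for $\alpha$.

  Let $w'\in wW(L)$ preserve the positive roots of $L$. It is a diagram
  automorphism of $\Psi$ times a reduced word whose inversions lie in
  $\Psi\setminus L$. Off these hyperplanes the Miura map is formally \'etale,
  so the action of $w$ on $\Op(\Psi)$ lifts uniquely to a Poisson automorphism
  $\tilde w\equiv w'\bmod\ep$ of $\Op(L)$, of finite order.

  By the first paragraph, $\tilde w$ differs from $w'$ by an automorphism of
  the kind described in the lemma. Those automorphisms form a pro-unipotent
  group. The first cohomology of a finite group with coefficients in a
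  $\mathbb Q$-vector space vanishes, so order by order in $\ep$ we find one of
  them that conjugates $w'$ to $\tilde w$.
\end{proof}

Composing over all nodes gives an equivariant Poisson map
$\mu_z=m\circ\gamma$, where $\gamma$ is small for the roots with
$\kappa_\beta>0$. On $\hat t\in\Lambda_z$, the terms $G_k$ are bounded and
their order of vanishing tends to infinity with $k$. Their linearizations send
$\Lambda_z$ to bounded series. So reparametrizations act by
\begin{equation}\label{diff}
  \delta\hat t=(f\hat t\,)_x+(\text{bounded series})\in\Lambda_z .
\end{equation}
It follows that the variational derivative of $\int fT(\mu_z\hat t\,)\,dx$ lies
in $\Lambda_z$. Hence $\Res_zT(\mu_z\hat t\,)\omega_\la$ depends only on the
class $[\hat t\,]\in H_z$, and reparametrizations act on $H_z$. Both this
residue and this action involve finitely many powers of $\ep$. By \eqref{diff},
the $t_\Psi$ with $\kappa>0$ are primary.

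\subsection{The local inversion}

\begin{lemma}\label{lem:lie}
  Let $\Psi$ be a node with $\kappa>0$, and let $b>2$ be real. The differential
  of $\h_\Psi/W(L)\to\h_\Psi/W(\Psi)$ at $t_\Psi$ maps the directions of weight
  $<b$ onto the space of components of weight $\le b$.
\end{lemma}

\begin{proof}
  Let $I$ be a linear combination of the generators of weight $\le b$, viewed
  as an invariant polynomial. Suppose that $dI$ kills the directions of weight
  $<b$. Put $e=e_\Psi$ and $Y=\nabla I(t_\Psi+e)$. Then $Y$ commutes with
  $t_\Psi+e$, its components have heights between $0$ and $b-1$, and
  $dI=\langle Y,\cdot\rangle$ on $\mathfrak l^{f_L}$.

  Suppose $Y\neq0$, and let $Y_k$ be its component of lowest height. Then
  $[t_\Psi,Y_k]=0$, so $Y_k\in\mathfrak l$. The $\mathfrak l$-component of
  $[t_\Psi,Y_{k+1}]+[e,Y_k]=0$ gives $[e_L,Y_k]=0$. So $Y_k$ pairs
  non-trivially with a direction of weight $k+1$, and $k+1\ge b$. Therefore
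  $Y=Y_k$ lies in $\mathfrak l$, has positive height and commutes with $e$.

  Since $L$ contains no component of $\Psi$, some simple root $\alpha$ lies
  outside the support of $Y$ and is adjacent to it. Then $[e_\alpha,Y]\ne0$,
  and no other term of $[e,Y]$ involves $\alpha$. This contradiction shows that
  $Y=0$. The gradients of the generators are independent at the regular element
  $t_\Psi+e$ \cite{Ko}, so $I=0$.
\end{proof}

Each node $\Psi$ has its own oper, obtained from the $\h_\Psi$-component of
$\hat t$ by the maps of Lemma~\ref{lem:equiv}. Consider the coefficient of
$\zeta^{-q}$ in one of its generators of weight $d$. We define its \emph{depth}
to be $\kappa d-q$. We call it \emph{free} if
\[
  q<q_0,\qquad\text{or}\qquad q=q_0,\ \ d\ge3,\ \ \kappa>0 .
\]
Call a node \emph{exposed} if $0<2\kappa<q_0$. For all other nodes with
$\kappa>0$, the coefficient $t_\Psi$ is part of $[\hat t\,]$.

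\begin{lemma}\label{lem:local}
  There is $\hat t\in\Lambda_z$ with prescribed class $[\hat t\,]$ and
  prescribed free coefficients of $\mu_z\hat t$. It can be chosen so that each
  non-free coefficient of weight $d$ is a polynomial in $\ep$, in
  $[\hat t\,]$, in the free coefficients of weight $<d$, and in their
  $x$-derivatives. The coefficients of this polynomial are holomorphic
  functions of the $t_\Psi$ with $\kappa>0$, omitting the exposed nodes with
  $L=\emptyset$.
\end{lemma}

\begin{proof}
  Going up the tree, we prove three statements for each node. Its free
  coefficients have depth $\ge0$. They can be prescribed. Each of its other
  coefficients is such a polynomial in $[\hat t\,]$ and in free coefficients of
  no greater depth.

  If $\kappa>0$ and a non-free $(d,q)$ depends on a free $(d',q')$, then
  $\kappa(d-d')\ge q-q'\ge0$. Equality $q=q'$ would force $d=2<d'$, so $q>q'$
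  and $d>d'$. This gives the assertion on weights. It also shows that the
  inequality of depths becomes strict when $\kappa$ is increased.

  Let $\kappa=0$. The Miura map is polynomial, and \'etale at $t_\Psi$. The
  coefficients with $q\ge q_0$ depend only on $[\hat t\,]$, and the others can
  be prescribed. They have $q\le0$ by (S2).

  Let $\kappa>0$. The arguments of $\mu_\Psi$ are the $\z_\Psi$-component of
  $\hat t$, of weight one, and the opers of the nodes below. Measure all depths
  with this $\kappa$. Then $t_\Psi$ has depth zero and all other coefficients
  of the arguments have positive depth. By homogeneity, the output of depth
  $a>0$ equals the differential of Lemma~\ref{lem:lie} applied to the input of
  depth $a$, plus a polynomial in $\ep$ and in inputs of smaller depth and
  their derivatives. Its coefficients are holomorphic in $t_\Psi$.

  Put $b=(a+q_0)/\kappa$. If $b\le2$, no output of depth $a$ is free. If $b>2$,
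  the free outputs are those of weight $\le b$. In that case the inputs of
  weight $<b$ are at our disposal: those in $\z_\Psi$ lie in $\Lambda_z^\perp$,
  and the others have $q<q_0$.

  The coefficients of depth $a$ form an eigenspace of a finite-order
  automorphism, namely $w$ composed with the scaling that returns $t_\Psi$ to
  itself. So Lemma~\ref{lem:lie} applies to them, and the available inputs map
  onto the free outputs. For $a<0$ no inputs are available, by (S2) and
  induction, so no outputs are free. For $a=0$ we solve for $t_\Psi$ by the
  implicit function theorem if the node is exposed. For $a>0$ we solve a linear
  system. Any surplus inputs are kept at their base values. The non-free inputs
  of depth $a$ depend only on inputs of smaller depth, so the recursion closes.

  Finally, let $\Psi$ be exposed with $L=\emptyset$. Then all inputs are
  available and $\mu_\Psi$ is \'etale at $t_\Psi$. We can therefore keep all
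  non-free outputs at their base values, and no function of $t_\Psi$ occurs.
\end{proof}

\subsection{The global inversion}

Let $\X$ be the space of families $U(z)$ of opers, with values in the local
system $\Op(\Phi_\nu)$, that are holomorphic on $C\setminus Z$ and have the
form $\mu_z\hat t_z$, $\hat t_z\in\Lambda_z$, at each $z\in Z$. At $\ep=0$
these are the deformations of $t$ with fixed pole orders. For generic $\la$ put
\[
  \W_\la=H\times\prod_{F(z)=\la}\Op(\Phi),\qquad
  \ev_\la:\X\to\W_\la,\quad U\mapsto\big([\hat t\,],U(z)\big).
\]
Give $\W_\la$ the Poisson operator $B_\la$ that equals $q_\la^{-1}\d_x$ on $H$
and $\mathcal J/\sigma(z)$ on the other factors. The sum
\[
  T_\nu=\sum_{z\in C_\nu}\Res_zT(U)\,\omega_\la
\]
is a well-defined density on $\W_\la$. It generates the reparametrizations of
the fields of the block $\nu$.

\begin{lemma}\label{lem:global}
  The map $\ev_\la$ is a bijection of $\X$ onto $\{T_1=\dots=T_N=0\}$.
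\end{lemma}

\begin{proof}
  The $T_\nu$ vanish on $\X$ by the residue theorem. At $\ep=0$ the kernel of
  $d\ev_\la$ is $H^0(\E^\perp)=0$. So $\ev_\la$ is injective near the base
  values, first at $\ep=0$ and then order by order.

  For surjectivity we construct the generators $U_d$ by induction on the
  weight. Lemma~\ref{lem:local} and the values over $\la$ prescribe the polar
  parts of $U_d\,\omega_\la$. For $d\geq3$, the residues at the poles of $t$
  are left free. The monodromy is finite, so by Serre duality the obstructions
  are the locally constant sections of the dual local system. For $d\ge3$ they
  must also vanish at the poles of $t$. Each $C_\nu$ contains a pole, so there
  is no obstruction for $d\ge3$. For $d=2$ the obstructions are the $T_\nu$.
\end{proof}

By injectivity, this construction can leave no choice open. We record three
consequences.
\begin{itemize}
\item[(a)] The interpolation problems have no homogeneous solutions. Taking
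  $d=2$ shows that $C_\nu$ is rational. If some generator of weight $\geq3$ is
  single-valued, then $t$ has only one pole on $C_\nu$. This is always so in
  rank $\ge3$, where some such generator is fixed by all diagram automorphisms.
\item[(b)] There are no surplus inputs in Lemma~\ref{lem:local}.
\item[(c)] A node other than $\Phi$ has no free coefficient with $q=q_0$, since
  those were not used. In particular, if it has $\kappa>0$, its components have
  rank $\le2$.
\end{itemize}

One obstacle to finiteness remains. At an exposed node, $t_\Psi$ is found by
interpolation and may depend on $\ep$, so a holomorphic function of it may be
an infinite series.

\begin{lemma}\label{lem:finite}
  Fix a generic $\la_0$. There are coordinates $y$ on $\X$, containing the
  fields in $H$, such that every generic $B_\la$ has finite order in the
  coordinates $(T_\nu,y)$. Its coefficients are polynomial in all variables
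  except some undifferentiated primary fields.
\end{lemma}

\begin{proof}
  Choose $z_\nu\in C_\nu\cap F^{-1}(\la)$ and replace the field $T(z_\nu)$ by
  $T_\nu$. The remaining fields of $\W_\la$ are coordinates on $\X$.

  Let $\Psi$ be exposed with $L\ne\emptyset$. We claim that its components have
  rank $\ge3$. Passing to a root of $\zeta$, we may assume that $\Psi$ is
  irreducible. For any node, the classes of $\kappa$ and $-\kappa$ modulo
  $\mathbb Z$ both occur as exponents in $\z_\Psi$, so (S2) gives
  $q_0-1\le2\kappa$. Applying this to a node below $\Psi$ we get
  $q_0-1<2\kappa<q_0$. Thus $2\kappa\notin\mathbb Z$, so $\dim\z_\Psi\ge2$, and
  the claim follows. By (c) and (a), $\Psi=\Phi$ and this is the only pole on
  $C_\nu$.

  In this case $t_\Phi$ is a holomorphic function of the free coefficients of
  depth zero. They have weight $\ge3$, since $2\kappa\notin\mathbb Z$, and they
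  are leading free coefficients. By (a) and the absence of obstructions, the
  sheaf of homogeneous solutions for $U_d$ is a sum of copies of
  $\mathcal O(-1)$. It becomes trivial when the condition at $z_\nu$ is
  dropped. So the leading free coefficients of $U_d$ equal a constant
  invertible matrix applied to $U_d(z_\nu)$, plus terms in the other data. We
  may therefore use the free coefficients of depth zero as coordinates, in
  place of as many components of $U(z_\nu)$.

  Call the resulting coordinates $y_\la$. By Lemma~\ref{lem:local}, every
  coefficient of $U$ is a polynomial in $\ep$, $y_\la$ and their derivatives.
  Its coefficients are holomorphic in the $t_\Psi$ that are part of
  $[\hat t\,]$ and have $\kappa>0$, and in the new coordinates. These
  distinguished variables are primary and are the same for all $\la$. So the
  changes between $y_\la$ and $y=y_{\la_0}$ are of this form in both
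  directions. The passage from the fields of $\W_\la$ to $(T_\nu,y_\la)$ is
  triangular, and $B_\la$ is polynomial in those fields. The lemma follows.
\end{proof}

\subsection{The reduction}

\emph{Scalar coordinates.} Each block has a primary coordinate. In rank $\ge2$,
take a generator of weight $\ge3$ at $z_\nu$, or the coefficient that replaced
it. In rank one, the block contributes at least three dimensions to
$E_{\la_0}$. If $H_z\ne0$ at a pole, take $t_\Phi$. If $\dim H_z\ge2$ at
another point, take the coefficient of $\zeta$ in $\hat t$. Otherwise
$\omega_{\la_0}$ has simple poles $z',z''\neq z_\nu$ at which $t$ is regular.
If both lie in $Z$, take $\hat t(z')-\hat t(z'')$. If $z'\notin Z$, replace
$T(z')$ by $T(z')-T(z'')$.

At a generic point this coordinate is non-zero. Let $\rho_\nu$ be its root of
weight one. Let $v$ be the other coordinates of the block, written in the
parameter $\int\rho_\nu\,dx$. The $v$ are scalars under reparametrization. The
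change from $y$ to $(\rho,v)$ is polynomial in $\ep$ in both directions, and it
involves no derivatives on primary fields. Hence $B_\la$ has finite order in
$(T,\rho,v)$.

Let $\ell_{j\nu}$ be the part of $\ell_j$ in the block $\nu$. The functional
$\int\ell_{j\nu}\,dx$ is a Casimir of $B_\la$, so it is invariant under
reparametrization. Therefore $\ell_{j\nu}$ differs by a total derivative from
$G_{j\nu}=\rho_\nu\psi_{j\nu}(v)$, where $\psi_{j\nu}$ is $\ell_{j\nu}$ written
in the new parameter. Put $\bar\ell_j=\sum_\nu G_{j\nu}=\ell_j+\d_xk_j$. We
impose the constraints
\[
  T_\nu=0,\qquad\bar\ell_j=c_j,
\]
where $c_j$ is the base value of $\ell_j$. By (S4) the matrix $G$ is
invertible. The second set of constraints therefore determines $\rho$ as a
function of $v$, without derivatives, and the $n$ fields $v$ are coordinates on
the constraint surface.

\emph{Finite order.} Since the $\ell_j$ are isotropic free fields,
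\[
  B_\la\,d\bar\ell^{\,*}=K\d_x,\qquad
  d\bar\ell\,B_\la\,d\bar\ell^{\,*}=\d_x\Theta\,\d_x
\]
with differential operators $K,\Theta$ of finite order. Let $X=B_\la\,dT^*$ be
the generator of reparametrizations. On the constraint surface $dT\,X=0$ and
$d\bar\ell\,X=\d_xG$. So the matrix of brackets of the constraints is
invertible in a formal neighbourhood of the surface. Dirac reduction \cite{DKV}
gives the Poisson operator
\[
  \Pi_\la=\mathcal DB_\la\mathcal D^*,\qquad
  \mathcal D=dv-A\,\d_x^{-1}d\bar\ell,\qquad A=(dv\,X)\,G^{-1}.
\]
Here $A$ is a matrix of functions linear in $v_x$. All the inverse derivatives
cancel:
\begin{equation}\label{final}
  \Pi_\la=dv\,B_\la\,dv^*+dv\,KA^T-AK^*dv^*-A\,\Theta A^T .
\end{equation}
So $\Pi_\la$ is a local operator of finite order.

\emph{Linearity in $\la$.} As an operator on $\X$, $\mathcal D$ does not depend
on $\la$ and kills reparametrizations. Let $\xi$ be a covector on $\X$ that
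annihilates reparametrizations, and extend it to $\W_\la$. Then $B_\la\xi$ is
tangent to $\X$ and is well defined modulo reparametrizations. We show that it
has a representative affine in $\la$. The argument uses only linear
differential operators, so it applies to the columns of $\mathcal D^*$.

Write $\xi$, on a tangent vector $Y(z)$, as
\[
  \xi(Y)=\int\Big(\sum_{F(z)=\la_0}\sigma(z)\,\eta_z\cdot Y(z)
  +q_{\la_0}\big(\phi,[d\mu^{-1}Y]\big)\Big)dx,\qquad\phi\in H .
\]
Then $Y_0=B_{\la_0}\xi$ satisfies $Y_0(z)=\mathcal J\eta_z$ over $\la_0$, and
$[d\mu^{-1}Y_0]=\d_x\phi$.

Choose a family $\theta(z)$ of covectors on $\Op(\Phi)$ with polar parts
$\eta_z/(F-\la_0)$ over $\la_0$, with $d\mu_z^*\theta\in\Lambda_z$ for
$z\in Z$, and holomorphic elsewhere. At $\ep=0$ the homogeneous problem defines
the sheaf $\E$. Since $H^1(\E)=0$, such a $\theta$ exists to all orders in
$\ep$.

Put $r=(F-\la)/(F-\la_0)$, so that $\omega_{\la_0}=r\,\omega_\la$. Apply the
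residue theorem to $(\la-\la_0)\,\theta\cdot Y\omega_\la$. It shows that on
$\W_\la$ the covector $\xi$ is represented by the values $(\la-\la_0)\theta(z)$
over $\la$, together with $r\phi+(\la-\la_0)[d\mu^*\theta]\in H$. Now consider
\[
  Y_\la=r\,Y_0+(\la-\la_0)\,\mathcal J\theta .
\]
Its poles over $\la_0$ cancel, so it is tangent to $\X$. Because
$\mathcal J=d\mu\,\d_x\,d\mu^*$, its image under $d\ev_\la$ is $B_\la\xi$. It
is affine in $\la$, so $\Pi_\la$ is a Poisson pencil.

\emph{The invariants.} At constant fields $A=0$, so the symbol of $\Pi_\la$ is
the $(v,v)$ block of that of $B_\la$. At $\ep=0$ the constraint surface is the
section $\ell=c$ of the cones $q_\la([t]_\nu,[t]_\nu)=0$. Its normal space is
spanned by the $[t]_\nu$ and the $q_\la^{-1}\ell_j$, so it is non-degenerate.
The $v$ are constant along the null directions $[t]_\nu$. Hence the metric of
$\Pi_\la$ is the induced metric, which is \eqref{iso}. In particular the $u^i$
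are coordinates and the pencil is semisimple.

On the constraint surface, the $(T,T)$ and $(T,v)$ blocks of the symbol of
$B_\la$ vanish, and the $(T,\rho)$ block is $\operatorname{diag}(\rho_\nu)$. So
the symbols of $\Pi_\la$ and $B_\la$ degenerate together, in particular at
$p=\alpha_i(t(z))$ with $F(z)=\la$. Comparing \eqref{fi} with \eqref{roots}
gives the value of $s_i$ in \eqref{main}.

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
  We have proved the first part of Theorem~\ref{th2}. Let a pencil satisfy (R)
  and (I). By Proposition~\ref{pr:data}, it has the same flat pencil and
  central invariants as the pencil \eqref{final} of a spectral datum. The two
  are Miura equivalent by \cite{DLZ1}. This completes Theorem~\ref{th2} and the
  sufficiency in Theorem~\ref{th1}. Necessity follows from
  Proposition~\ref{pr:nec} and the Miura invariance of $R$.
\end{proof}

\section{Examples}

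Neither condition of Theorem~\ref{th1} is automatic. The Toda pencil violates
(R). On the orbit spaces of $H_3$, $H_4$ and $I_2(5)$, with equal constant
central invariants, \eqref{disp} shows that (R) holds and (I) fails.

In rank one we write $a=\alpha(t)$ and normalize
$\langle\alpha,\alpha\rangle=1$.

\subsection{Case $A_1$: structures of KdV type}

Denote the two fields of \cite{LSV} by $v,w$. For their pencil $g_{\la,13}$
with $R_3^{(2)}$, the dispersion relation is $p^2=(z-w)^2-v^2$ with $\la=z^2$.
There is one block, with $F=z^2$ and $\sigma=-1/(2z)$, and $\ell$ is the
leading coefficient of $a$ at infinity. Formula \eqref{main} gives their values
$s_i=\mp1/(8\sqrt{u^i})$.

For their pencil $g_{\la,11}$ the relation is $p^2=v(\la v-w\mp1)$. There are
two KdV blocks $a_\pm=x_\pm z^{1/2}+y_\pm z^{-1/2}+\dots$, with $F=z$ and
opposite constants $\sigma$. They are glued by $\ell_1=x_+-x_-$ and
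$\ell_2=y_+-y_-$.

\subsection{Case $A_1$: a family in $n$ components}

Let $P$ have degree $n$, and let $Q$ have $n+1$ simple zeros $e_k$, none of
them a zero of $P$. Take $F=z$, $\sigma=P/Q$ and
$a^2=\rho^2\prod_j(z-u^j)/P(z)$. The coordinates on $H$ are the values
$a(e_k)$, and (S1)--(S3) hold. The form $\ell=\sum b_k\sqrt{P(e_k)}\,a(e_k)$
is isotropic if
\[
  \sum_kb_k^2Q'(e_k)=\sum_kb_k^2e_kQ'(e_k)=0 .
\]
We obtain the flat pencil
\[
  f^i=-\frac{4Q(u^i)}{\prod_{j\ne i}(u^i-u^j)}
  \Big(\sum_kb_k\prod_j\sqrt{e_k-u^j}\Big)^2 .
\]
It does not depend on $P$. For each $P$ it has a deformation of finite order
with $s_i=-P(u^i)/(4Q(u^i))$.

\subsection{Drinfeld--Sokolov blocks and their couplings}

Let $\Phi$ have rank $r\ge2$ and Coxeter number $h$. In the
\emph{Drinfeld--Sokolov block}, the basic invariant of $t$ of degree $h$ is
linear in $z$ and the others are constant. It has $r$ branch points. Take $F=z$
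and $\sigma$ constant. The coordinates on $H$ are the coefficients $x,y$ of
$z^{\pm1/h}$, and we normalize them so that $q_\la=xy$. The choice $\ell=x$
gives the class of the Drinfeld--Sokolov pencil, with central invariants
proportional to $1/\langle\alpha_i,\alpha_i\rangle$, as in \cite{DLZ2}.

Now take $N$ such blocks, of arbitrary types. The forms
$\ell_\nu=x_\nu+\sum_\mu\beta_{\nu\mu}y_\mu$ are isotropic for every
skew-symmetric matrix $\beta$. Each $\beta$ therefore couples the $N$ pencils
into a single pencil of finite order.

For $A_2$, $B_2$ and $G_2$ one may also take $\sigma=1/z$. Then $H=\h$ is the
fibre at $z=0$, and $\ell$ is an isotropic covector. This gives two-component
pencils of finite order with
$s_i=-1/(4\langle\alpha_i,\alpha_i\rangle u^i)$.

\subsection{Other blocks of higher rank}

Condition (S3) leaves few blocks. We list those with monodromy in the Weyl
group, apart from the classical types of rank at most four. We do not tabulate
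the others, and the theorems do not depend on any list.

\begin{proposition}
  Consider a block of rank $r\ge2$ with monodromy in $W(\Phi)$. It has one
  pole, say $z=\infty$. If $\Phi$ is exceptional, it is the Drinfeld--Sokolov
  block. If $\Phi$ is classical and $r\ge5$, then in standard coordinates
  $\prod(p^2-t_j^2)$ has degree one in $z$; in type $A$ the same holds for
  $\prod(p-t_j)$, after adding a common polynomial to the $t_j$.
\end{proposition}

\begin{proof}
  There is one pole by (a). At the top node let $\kappa$ have denominator $k$,
  and let $h'$ be the largest of $2$ and the Coxeter numbers of the components
  of $L$. The output with $d=h$ and $q=q_0+1$ is not free and has
  $b=h-1/\kappa$. If $b>h'$, all inputs of this depth are available, which
  contradicts (b). So $k\ge1/\kappa\ge h-h'$. Also $t_\Phi$ is an eigenvector
  of $w$. Hence $k$ divides a degree of $W$, and
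  $\operatorname{rank}L\le r-\varphi(k)$, with $\varphi$ Euler's function.

  Using these inequalities alternately gives $k\ge12,24,28$ for $E_8$,
  $k\ge6,10,14,16$ for $E_7$, $k\ge6,8,10$ for $F_4$, and $k\ge4$ for $G_2$.
  For $E_6$ we get $k\ge4,6$. The value $6$ requires $L=D_4$, whose normalizer
  acts on $\z_\Phi$ through $S_3$, so it is excluded, and then $k\ge9,10$. In
  every case $\kappa=1/h$, which gives the Drinfeld--Sokolov block.

  In the classical case consider the leading coefficients of the $t_j$ (type
  $A$) or of the $\pm t_j$. The non-zero ones fall into orbits of size $k$. A
  non-zero value of multiplicity $l\geq2$ has $h-l>k$ when $r\ge5$. So either
  $h'=2$ or $h'$ comes from the zero coordinates. In both cases
  $h-h'\le1/\kappa$ forces a single orbit and $\kappa=1/k$.

  The roots of $L$ have no poles. In rank $\ge3$ this is (c). In rank $\le2$ a
  pole would have order at least $1/3$ in type $A$ and $1/4$ otherwise, which
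  is not less than $\kappa$. So the remaining $t_j$ are bounded, up to a common
  polynomial in type $A$.
\end{proof}

\section{Appendix: central invariants and the dispersion relation}

Set $\ep=1$. Let $\Pi$ be a member of the pencil \eqref{pencil}, with
hydrodynamic part $P$, and put $S=p\,\pi(u,p)$. For a covector $\xi(x)$ let
$\mathsf L$ be the linearization of the vector field $\Pi\xi$. Let $K$ be the
symbol of $-\mathsf L^*$ at constant $u$ and $\xi$. In the proof of
Proposition~\ref{pr:nec}, $\operatorname{ad}\xi=K(\d_x)$ for constant $\xi$.

\begin{lemma}\label{lem:transport}
  Let $p=a(u)$ be a zero of $\det S$ of multiplicity $k$. Then $a$ is flat, and
  $\Res_{p=a}\tr(KS^{-1}S_p)=k\,(\xi,da)$.
\end{lemma}

\begin{proof}
  By the Jacobi identity, the derivative of $\Pi$ along $\Pi\xi$ is
  $\mathsf L\Pi+\Pi\mathsf L^*$. Expand the full symbols of $\Pi$, $\mathsf L$
  and $-\mathsf L^*$ by the number of derivatives of $u$ and $\xi$, as
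  $S+S_1+\dots$, $L+L_1+\dots$ and $K+K_1+\dots$. In degree zero, $LS=SK$. In
  degree one, with a dot for the derivative along $P\xi$,
  \[
    \dot S=L_1S+LS_1+L_pS_x-S_1K-SK_1-S_pK_x .
  \]
  Multiply by $S^{-1}$, take the trace and substitute $L=SKS^{-1}$. The terms
  with $S_1$ cancel, and
  \[
    (\log\det S)^{\textstyle\cdot}=\tr(L_1-K_1)
    +\d_p\tr(KS^{-1}S_x)-\d_x\tr(KS^{-1}S_p).
  \]
  The residue at $p=a$ gives $k\,da\cdot P\xi=\d_x\Res\tr(KS^{-1}S_p)$. On the
  other hand, $da\cdot P\xi=\d_x(\xi,da)-\xi\cdot P\,da$. Since $\xi$ is
  arbitrary, $P\,da=0$, which says that $a$ is flat. The formula for the
  residue follows.
\end{proof}

\begin{proposition}
  For every semisimple pencil, $\la=\la_i(u,p)$ solves \eqref{disp}.
\end{proposition}

\begin{proof}
  If $\la_i\equiv u^i$, then $s_i=0$ and there is nothing to prove. Otherwise,
  since $R$ is even in $p$, we have $\la_i=u^i+b(u)p^{2j}+\dots$ with $b\ne0$.
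  Put $u^i=\la+y^{2j}$. The equation $\la_i(u,a)=\la$ has a formal solution
  $a=(-b)^{-1/2j}y+\dots$.

  The proof of Lemma~\ref{lem:transport} applies to Laurent series in $p-a$
  over the field of Laurent series in $y$, so $a$ is flat. Then $(da,da)$ is
  independent of $y$. It has leading order $y^{2-2j}$, so $j=1$ and
  $b=f^is_i$. The metric is regular in the variable $y$, and a flat function
  that vanishes on $y=0$ is a multiple $c(\la)\tau_i$. Comparing leading terms
  gives $c^2=-1/(4s_i(\la))$.
\end{proof}

\end{document}
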